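\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[in,headings]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Frame flows in dimension four]{Frame flow ergodicity on four-manifolds under a conformal Ricci condition}
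\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D40, 37A25, 53C24, 53C27}
\keywords{Frame flow ergodicity, Holonomy, Pestov identity, Conformal Killing tensors, Polynomial maps between spheres}

\begin{document}

\begin{abstract}
We prove Brin's holonomy conjecture for every smooth, closed, negatively curved four-manifold whose conformal class contains a metric satisfying a weak bound on the trace-free Ricci tensor: the frame flow is ergodic unless a finite cover is K\"ahler. The bound only compares the curvature of a plane with that of its orthogonal complement, and allows a ratio of $97$ between them. No pinching is assumed.

The proof has two parts. An asymmetric Weitzenb\"ock formula excludes flow-invariant complex structures of degree at least $8$ in the velocity. Those of degree $2$, $4$ and $6$ are excluded on all negatively curved four-manifolds, by factoring polynomial maps $S^3\to S^2$ and using a logarithmic Pestov identity.
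\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $(M^n,g)$ be a smooth, closed, connected, oriented manifold with sectional curvature $K<0$. The \emph{frame flow} moves a direct orthonormal frame by parallel transport along the geodesic issued from its first vector. It preserves the natural volume on the frame bundle $FM$. It is not ergodic if $g$ is K\"ahler and $n\geq4$, since $\langle Jw_1,w_2\rangle$ is then a first integral.

Brin \cite[Conjectures 2.6 and 2.9]{Bri82} conjectured that the frame flow is ergodic when $g$ is strictly $1/4$-pinched and, more generally, whenever the holonomy group is $\SO(n)$. We call the second assertion the \emph{holonomy conjecture}. Ergodicity is known in the following cases:
\begin{itemize}
\item If $n$ is odd and $n\neq7$, by Brin and Gromov \cite{BG80}.
\item If the pinching constant is close to $1$, by \cite{BK84,BP03}.
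\item Under much weaker pinching, $0.2928\ldots$ for $n=4$, by Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS24}.
\item Under strict $1/4$-pinching in all dimensions, by Zhang and Zhang \cite{ZZ26}.
\end{itemize}
Complex hyperbolic manifolds show that the last constant is optimal. To go below it, one has to recognize the K\"ahler metrics among the non-ergodic ones. We do this in dimension four, the lowest one in which the question arises.

\subsection{Frame flow ergodicity}

For a tangent $2$-plane $P$ of a four-manifold, let $P^\perp$ be the orthogonal plane. Set $\varepsilon_0=49-20\sqrt6$, so that $1/98<\varepsilon_0<1/97$. We consider the condition
\begin{equation}\label{eq:H}
K(P)<\varepsilon_0\,K(P^\perp)\quad\text{for all tangent planes }P.
\end{equation}
Applied to $P$ and to $P^\perp$, it implies $K<0$. It then says that $K(P)/K(P^\perp)>\varepsilon_0$.

\begin{thm}\label{thm:main}
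Let $(M,g)$ be a smooth, closed, connected, oriented four-manifold of negative sectional curvature. Assume that some metric conformal to $g$ satisfies \eqref{eq:H}. Then either the frame flow of $g$ is ergodic, or a finite cover of $(M,g)$ is K\"ahler. In particular, the frame flow is ergodic if the holonomy group is $\SO(4)$.
\end{thm}

Condition \eqref{eq:H} is a bound on the trace-free Ricci tensor $\Ric_0$. Indeed, $K(P)-K(P^\perp)=\tr_P\Ric_0$, so for a negatively curved metric it reads
\[
|\tr_P\Ric_0|<\frac{2\sqrt6}{5}\,|K(P)+K(P^\perp)|,\qquad \frac{2\sqrt6}{5}=0.9797\ldots
\]
The same inequality with constant $1$ holds for \emph{every} negatively curved metric. No bound on $\max|K|/\min|K|$ is involved, even at a single point. Theorem \ref{thm:main} covers the pointwise $1/97$-pinched metrics, a $\mathcal C^2$-neighborhood of each negatively curved Einstein metric, and all negatively curved metrics conformal to one of these. By a theorem of Wu \cite{Wu26}, the ergodic flows that it produces are exponentially mixing.

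\subsection{Invariant complex structures}

Our second result needs no hypothesis beyond $K<0$.

\begin{df}\label{df:inv}
An \emph{invariant complex structure} assigns smoothly to each $(x,v)\in SM$ an orthogonal complex structure $F(x,v)$ of $T_xM$, which is parallel along the geodesic flow and is an even polynomial function of $v$. Its \emph{degree} is the least integer $2k$ such that $F$ is the restriction of a homogeneous polynomial of degree $2k$ on every fiber.
\end{df}

Degree $0$ corresponds to K\"ahler structures. A non-ergodic frame flow yields an invariant complex structure on a finite cover, as we recall in Section \ref{sec:erg}.

\begin{thm}\label{thm:low}
Let $(M,g)$ be a smooth, closed, connected, oriented four-manifold of negative sectional curvature. If it has an invariant complex structure of degree at most $6$, then $g$ is K\"ahler.
\end{thm}

We follow \cite{CLMS24} in reducing ergodicity to a vanishing theorem for the top coefficient of a polynomial invariant. Spinorial factorizations and Weitzenb\"ock formulas were applied to this problem in \cite{ZZ26}, which is the closest earlier work. The relation between Pestov and Weitzenb\"ock identities is explained in \cite{CLMS25a}.

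Three further ingredients are used here. First, we weight the two Weitzenb\"ock formulas of dimension four so that the $4$-form in Thorpe's trick \cite{Tho72} cancels exactly. Second, we split off linear factors from $F$, an operation analogous to the factorizations of Uhlenbeck \cite{Uhl89} and Paternain \cite{Pat11}. This produces Hermitian structures of both orientations, which negative curvature forbids. Third, in degree $6$ such a factor may not exist. We then use a resultant and a logarithmic form of the Pestov identity on the frame bundle \cite{CLMS25b}.

\subsection{Perspectives}

We do not prove the full holonomy conjecture in dimension four. What remains is the case where \eqref{eq:H} fails throughout the conformal class and the invariant has degree at least $8$. The top coefficient then still factors on each fiber, but we do not know that its factors vary smoothly with the base point. Our methods use the splitting of $\Lambda^2$ throughout and give nothing in higher dimensions.

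\subsection{Organization of the paper}

Section \ref{sec:geo} sets up the spinor notation and the local theory of conformal Killing tensors. Section \ref{sec:id} contains the integral identities, and Section \ref{sec:alg} the algebra of polynomial maps $S^3\to S^2$. The two theorems are proved in Section \ref{sec:erg}.

\section{Four-dimensional geometry}\label{sec:geo}

From now on, $M$ is a closed, connected, oriented four-manifold with $K<0$.

\subsection{Curvature}

We identify bivectors with skew endomorphisms by $(x\wedge y)z=\langle x,z\rangle y-\langle y,z\rangle x$, and oriented planes with unit simple bivectors. The symmetric endomorphism $\cR$ of $\Lambda^2=\Lambda^+\oplus\Lambda^-$ is defined by $\cR(x\wedge y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$. Thus $\langle\cR P,P\rangle=-K(P)>0$.

A bivector $\xi$ is simple exactly when $\langle *\xi,\xi\rangle=0$. Finsler's lemma on pairs of quadratic forms \cite{Fin37} therefore gives the following form of Thorpe's trick.

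\begin{lem}\label{lem:thorpe}
If a symmetric endomorphism $A$ of $\Lambda^2\R^4$ satisfies $\langle AP,P\rangle>0$ for all planes $P$, then $A+t*$ is positive definite for some $t\in\R$.
\end{lem}

Using a partition of unity, we fix a smooth function $t$ on $M$ such that
\begin{equation}\label{eq:t}
\cR+t*>0.
\end{equation}

\subsection{Spinors}

Let $[a,b]$ be the determinant on $\C^2$, and let $j(a_1,a_2)=(-\bar a_2,\bar a_1)$. We identify $\R^4$ with the algebra $\HH$ of complex $2\times2$ matrices commuting with $j$, so that $\C^4=M_2(\C)$. The squared norm extends to $Q=\det$, and quaternionic conjugation extends to the adjugate $v\mapsto v^*$.

The group $\SU(2)\times\SU(2)$ acts by $v\mapsto g_+vg_-^*$. We orient $\HH$ so that the first factor has Lie algebra $\Lambda^+$. The null vectors of $Q$ are the matrices $\zeta=\zeta(\alpha,\beta)$ given by
\begin{equation}\label{eq:zeta}
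\zeta a=[\beta,a]\,\alpha,\qquad \zeta^*a=-[\alpha,a]\,\beta,\qquad \alpha,\beta\in\C^2.
\end{equation}
The group acts on $(\alpha,\beta)$ by $(g_+\alpha,g_-\beta)$, and the complex conjugate of $\zeta(\alpha,\beta)$ is $\zeta(j\alpha,j\beta)$. We write $\cQ\cong\PP^1\times\PP^1$ for the quadric $\{Q=0\}\subset\C\PP^3$.

Let $V_{a,b}$ be the space of polynomials of bidegree $(a,b)$ in $(\alpha,\beta)$. For $a+b$ even, it is an irreducible representation of $\SO(4)$, and we use the same symbol for the associated bundle. In particular, $V_{1,1}=T^*M\otimes\C$. If $(\omega_i^\pm)$ are orthonormal bases of $\Lambda^\pm$, then on $V_{a,b}$
\begin{equation}\label{eq:cas}
-\sum_i(\omega_i^+)^2=\frac{a(a+2)}2,\qquad-\sum_i(\omega_i^-)^2=\frac{b(b+2)}2.
\end{equation}

\subsection{Conformal Killing tensors}

For a section $f$ of $V_{a,b}$, possibly with values in a tensor bundle, set
\[
(\cD f)(\alpha,\beta)=(\nabla_{\zeta(\alpha,\beta)}f)(\alpha,\beta).
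\]
This is the component of $\nabla f$ in $V_{a+1,b+1}$. The operator $\cD$ is a derivation for the product of polynomials. Solutions of $\cD f=0$ are called \emph{conformal Killing tensors of type $(a,b)$}.

For scalar-valued $f$, this equation is conformally invariant \cite{Feg76}. Indeed, passing to $e^{2\phi}g$ and rescaling frames adds $\nabla\phi\wedge\zeta$ to $\nabla_\zeta$. This bivector multiplies both $\alpha$ and $\beta$ by $d\phi(\zeta)/2$, so $e^{(a+b)\phi/2}f$ solves the new equation.

The next lemma is standard; compare \cite{Bar97}.

\begin{lem}\label{lem:zero}
Let $f\not\equiv0$ satisfy $\cD f=0$, and let $Z$ be the set of points of $M$ where $f$ vanishes. Then $Z$ has measure zero and $M\setminus Z$ is connected. There are Lipschitz functions $0\leq\chi_\nu\leq1$, vanishing near $Z$, which converge to $1$ in $H^1(M)$.
\end{lem}

\begin{proof}
The symbol of $\cD$ at a complex covector $\xi\neq0$ is multiplication by the nonzero polynomial $\xi(\zeta)$, so it is injective. By the Nullstellensatz, its maximal minors generate all monomials in $\xi$ of some degree $N$. Hence $|\nabla^Nf|\leq C\sum_{r<N}|\nabla^rf|$. By Gr\"onwall's lemma, $f$ vanishes to order less than $N$ at each point.

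Suppose that $f$ vanishes to order exactly $r\geq1$ at $x$. Then $\nabla^rf(x)$ is a nonzero symmetric tensor, and it is the differential of $\nabla^{r-1}f$ at $x$. If this differential had rank one, we would have $\nabla^rf(x)=\xi^{\otimes r}\otimes f_0$ with $f_0$ in the kernel of the symbol at $\xi$. So its rank is at least two.

It follows that $Z$ is covered by countably many submanifolds of codimension two. Such a compact set has zero $H^1$-capacity, which gives the three assertions.
\end{proof}

\begin{lem}\label{lem:factor}
Let $s\not\equiv0$ be a scalar-valued solution of $\cD s=0$. Let $f$ be a smooth, nowhere vanishing section of some $V_{a,b}$ over an open set. If $f_x$ divides a power of $s_x$ at each point $x$, then $\cD f=\theta(\zeta)f$ for a smooth complex $1$-form $\theta$.
\end{lem}

\begin{proof}
On $\{s\neq0\}$, the degree of the reduced curve $\{s_x=0\}\subset\cQ$ is lower semicontinuous. It is therefore locally constant on a dense open set. Let $x_0$ be in this set and let $y_0$ be a generic point of a component of the curve.

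The roots of $s_x$ on a generic plane section of $\cQ$ cannot split for $x$ near $x_0$, since their number is at most the reduced degree. A root of constant multiplicity is smooth by the implicit function theorem. Near $(x_0,y_0)$ we may thus write $s$ and $f$ as units times powers of a smooth function $\ell$ that is holomorphic and submersive on the fibers.

The equation $\cD s=0$ forces $\cD\ell$ to vanish on $\{\ell=0\}$. Hence $\cD f/f$ has no pole along any component of the curve, and is a polynomial of bidegree $(1,1)$. So $f$ divides $\cD f$ on a dense set. Since $f$ vanishes nowhere, this holds everywhere and the quotient is smooth.
\end{proof}

\section{Integral identities}\label{sec:id}

\subsection{An asymmetric Weitzenb\"ock formula}

Let $f$ be a section of a bundle associated with a unitary representation $V$ of $\SO(4)$. Define
\[
\cB^\pm=-\sum_i\omega_i^\pm\otimes\omega_i^\pm\in\mathrm{End}(T^*M\otimes V),\qquad
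\cW^\pm(f)=\sum_i\re\langle\cR(\omega_i^\pm)\cdot f,\,\omega_i^\pm\cdot f\rangle.
\]
The following formulas are classical \cite{Hom06,SW10}.

\begin{lem}\label{lem:weitz}
We have $\langle\cB^\pm\nabla f,\nabla f\rangle=\dv Y^\pm+\cW^\pm(f)$, where
\[
Y^\pm=-\sum_{i,r}\re\langle\omega_i^\pm\cdot\nabla_{e_r}f,f\rangle\,\omega_i^\pm e_r.
\]
\end{lem}

\begin{proof}
Omit the superscripts. The left-hand side equals
\[
-\sum_{i,r,l}\langle\omega_ie_r,e_l\rangle\re\langle\omega_i\cdot\nabla_rf,\nabla_lf\rangle
=\dv Y+\sum_{i,r,l}\langle\omega_ie_r,e_l\rangle\re\langle\omega_i\cdot\nabla^2_{l,r}f,f\rangle.
\]
Now $\sum_{r,l}\langle\omega_ie_r,e_l\rangle\nabla^2_{l,r}f=-\cR(\omega_i)\cdot f$, and $\omega_i$ acts skew-adjointly.
\end{proof}

\begin{pps}\label{pps:high}
If some metric conformal to $g$ satisfies \eqref{eq:H}, then every conformal Killing tensor of type $(b+2,b)$ with $b\geq8$ vanishes.
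\end{pps}

\begin{proof}
By conformal invariance, we may assume that $g$ satisfies \eqref{eq:H}. Let $a=b+2$. The space $V_{1,1}\otimes V_{a,b}$ is the orthogonal sum of the four spaces $V_{a\pm1,b\pm1}$. The Casimir operator of $\Lambda^+$ on it is the sum of those of the two factors and of $2\cB^+$. By \eqref{eq:cas}, $\cB^+$ therefore acts by $a/2$ on $V_{a+1,b\pm1}$ and by $-(a+2)/2$ on $V_{a-1,b\pm1}$. The same holds for $\cB^-$ with $b$ in place of $a$.

Thus $b\,\cB^++(b+4)\cB^-$ is zero on $V_{a-1,b+1}$, and negative on $V_{a+1,b-1}$ and $V_{a-1,b-1}$. If $\cD f=0$, Lemma \ref{lem:weitz} gives
\begin{equation}\label{eq:asym}
\int_M b\,\cW^+(f)+(b+4)\,\cW^-(f)\leq0.
\end{equation}

We claim that the integrand is positive wherever $f\neq0$. Set $\kappa=(b+2)/\sqrt{b(b+4)}$, and let $\cR_\kappa$ be obtained from $\cR$ by multiplying its two off-diagonal blocks by $\kappa$. Consider
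\[
\Psi=\sqrt b\,\sum_i\omega_i^+\otimes(\omega_i^+\cdot f)+\sqrt{b+4}\,\sum_i\omega_i^-\otimes(\omega_i^-\cdot f)\ \in\ \Lambda^2\otimes V_{a,b}.
\]
Since $2\kappa\sqrt{b(b+4)}=b+(b+4)$, the integrand in \eqref{eq:asym} equals $\langle\cR_\kappa\Psi,\Psi\rangle$. By \eqref{eq:cas}, both summands of $\Psi$ have squared norm $\frac12b(b+2)(b+4)|f|^2$. Hence $\langle*\Psi,\Psi\rangle=0$.

For every plane $P$, we have
\[
2\langle\cR_\kappa P,P\rangle=(\kappa+1)|K(P)|-(\kappa-1)|K(P^\perp)|.
\]
For $b\geq8$, we have $\kappa\leq5/(2\sqrt6)$, so $(\kappa-1)/(\kappa+1)\leq\varepsilon_0$. The last expression is therefore positive by \eqref{eq:H}. Lemma \ref{lem:thorpe} provides $t'$ with $\cR_\kappa+t'*>0$, and
\[
\langle\cR_\kappa\Psi,\Psi\rangle=\langle(\cR_\kappa+t'*)\Psi,\Psi\rangle>0.
\]
This proves the claim, and \eqref{eq:asym} gives $f=0$.
\end{proof}

\subsection{Complex structures of opposite orientations}

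The next statement is a version with singularities of known integral formulas for Hermitian structures and umbilic distributions; see \cite{Wal90}. In a frame, an orthogonal complex structure in $\Lambda^\pm$ is a unit imaginary quaternion.

\begin{pps}\label{pps:lines}
Let $s\not\equiv0$ be a scalar-valued solution of $\cD s=0$, and let $\Omega=\{s\neq0\}$. There is no pair of smooth orthogonal complex structures $J_\pm\in\Lambda^\pm$ on $\Omega$, each defined up to sign, such that $[\alpha,J_+\alpha]$ and $[\beta,J_-\beta]$ divide $s$ at every point.
\end{pps}

\begin{proof}
Suppose that such a pair exists. Locally, complete $J=J_1=J_+$ to a quaternionic frame $(J_1,J_2,J_3)$ of $\Lambda^+$, and put $\omega_i=J_i/\sqrt2$. Write $\nabla\omega_1=p\otimes\omega_2+q\otimes\omega_3$.

By Lemma \ref{lem:factor}, $[\alpha,(\nabla_\zeta J)\alpha]=0$ whenever $J\alpha=i\alpha$ and $\zeta=\zeta(\alpha,\beta)$. For such $\alpha\neq0$, we have $J_3\alpha=-iJ_2\alpha$ and $[\alpha,J_2\alpha]\neq0$. So $p-iq$ vanishes on the $i$-eigenspace of $J$, which means that $q=Jp$. Using $[\omega_1,\omega_2]=\sqrt2\,\omega_3$ and its cyclic permutations, we find
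\[
\langle\cB^+\nabla\omega_1,\nabla\omega_1\rangle=-2\langle Jp,q\rangle=-|\nabla\omega_1|^2,\qquad
\cW^+(\omega_1)=2\sum_{i=2,3}\langle\cR\omega_i,\omega_i\rangle.
\]
The vector field $Y^+$ of Lemma \ref{lem:weitz} does not depend on the sign of $\omega_1$, and $|Y^+|\leq C|\nabla\omega_1|$. With the cutoffs of Lemma \ref{lem:zero},
\[
\int\chi_\nu^2\big(\cW^+(\omega_1)+|\nabla\omega_1|^2\big)=2\int\chi_\nu\langle\nabla\chi_\nu,Y^+\rangle
\leq\int\chi_\nu^2|\nabla\omega_1|^2+C^2\int|\nabla\chi_\nu|^2.
\]
The same argument applies to $J_-$. Adding the two inequalities, we obtain
\[
\limsup_{\nu\to\infty}\int\chi_\nu^2\big(\cW^+(J_+)+\cW^-(J_-)\big)\leq0.
\]
The bracket is a positive multiple of the trace of $\cR$ on the sum of a plane in $\Lambda^+$ and a plane in $\Lambda^-$. The trace of $*$ on this space is zero. By \eqref{eq:t}, the bracket is bounded below by a positive constant, a contradiction.
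\end{proof}

\subsection{A logarithmic Pestov identity}

The following inequality allows an arbitrary complex $1$-form in the equation. Its proof combines the commutator computation behind the Pestov identity with the regularization used in the Poincar\'e--Lelong formula.

\begin{pps}\label{pps:log}
Let $f$ be a smooth section of $V_{a,b}$ with $a+b>0$, nonzero almost everywhere on $M$. Assume that $\cD f=\theta(\zeta)f$ for a smooth complex $1$-form $\theta$. Then the function $t$ of \eqref{eq:t} satisfies
\[
(a-b)\int_Mt>0.
\]
\end{pps}

\begin{proof}
Let $B_x$ and $Y_\xi$ be the standard horizontal and fundamental vertical fields on $FM$. They preserve the volume, and $[B_x,B_y]=-Y_{\cR(x\wedge y)}$, where $\cR$ is read in the frame. Write $e_1+ie_2=\zeta(\alpha_0,\beta_0)$ and set
\[
P=e_1\wedge e_2,\qquad E=B_{e_1}+iB_{e_2},\qquad\varphi(w)=f(w\alpha_0,w\beta_0).
\]
We still write $\theta$ for the function $\theta(we_1+iwe_2)$. Then
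\[
E\varphi=\theta\varphi,\qquad[E,\bar E]=2iY_{\cR P},\qquad iY_P\varphi=\tfrac{a+b}2\varphi,\qquad iY_{*P}\varphi=\tfrac{a-b}2\varphi.
\]
Put $\eta=\bar E\varphi+\bar\theta\varphi$. We compute
\[
E|\varphi|^2=\varphi\bar\eta,\qquad E\eta=[E,\bar E]\varphi+2\re(\bar E\theta)\varphi+\theta\eta.
\]
For $\epsilon>0$, it follows that
\[
\bar EE\log(|\varphi|^2+\epsilon)=\frac{\epsilon|\eta|^2}{(|\varphi|^2+\epsilon)^2}+\frac{2\re(\bar E\theta)|\varphi|^2+\varphi\,\overline{[E,\bar E]\varphi}}{|\varphi|^2+\epsilon}.
\]
Integrate the real part over $FM$, discard the first term on the right and let $\epsilon\to0$. Dominated convergence applies: the logarithmic derivative of a binary form of given degree has bounded $L^1$ norm on $\PP^1$, so $Y_\xi\varphi/\varphi$ has bounded $L^1$ norm on the fibers. Since $\int\bar E\theta=0$, we obtain
\begin{equation}\label{eq:log}
\int_MI(\cR)\leq0,\qquad\text{where}\quad I(A)=\int_{F_xM}\re\frac{iY_{AP}\varphi}{\varphi}.
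\end{equation}
Here $A$ is a symmetric endomorphism of $\Lambda^2T_xM$, and the fiber has volume one. We have $I(\mathrm{id})=(a+b)/2$ and $I(*)=(a-b)/2$.

We now show that $I(\rho\otimes\rho)\geq0$ for every $\rho\in\Lambda^2T_xM$. Let $\mu$ be the invariant probability measure on $\cQ$. For $z\in\C$, set
\[
G(z)=\int_{F_xM}\log\big|f(e^{z\rho}w\alpha_0,e^{z\rho}w\beta_0)\big|\,dw.
\]
This function is subharmonic and independent of $\re z$, so $r\mapsto G(ir)$ is convex. Consider the two functions on $\cQ$
\[
\psi=\frac d{dr}\Big|_{r=0}\log\big|f(e^{ir\rho}\alpha,e^{ir\rho}\beta)\big|,\qquad
m=\frac d{dr}\Big|_{r=0}\log|e^{ir\rho}\zeta|.
\]
At the point defined by a frame $w$, we have $m=\langle\rho,wP\rangle$. Hence $I(\rho\otimes\rho)=\int m\psi\,d\mu$. The image of $\mu$ under $e^{ir\rho}$ has density $(|e^{-ir\rho}\zeta|/|\zeta|)^{-4}$. Therefore
\[
\frac d{dr}G(ir)=\int_{\cQ}\psi\,\Big(\frac{|e^{-ir\rho}\zeta|}{|\zeta|}\Big)^{-4}d\mu,\qquad
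0\leq\frac{d^2}{dr^2}\Big|_{r=0}G(ir)=4\int_{\cQ}m\psi\,d\mu.
\]
It follows that $I(A)>0$ for every positive definite $A$. By \eqref{eq:log},
\[
0<\int_MI(\cR+t*)\leq\frac{a-b}2\int_Mt.\qedhere
\]
\end{proof}

\section{Polynomial maps from $S^3$ to $S^2$}\label{sec:alg}

In this section, $F:\HH\to\im\HH$ is a homogeneous polynomial map of degree $2k\geq2$ with $|F(v)|=|v|^{2k}$, extended to $\C^4$. We assume that $F$ is not divisible by $Q$, and we set
\begin{equation}\label{eq:s}
s(\alpha,\beta)=[\alpha,F(\zeta)\alpha]\ \in\ V_{2k+2,2k}.
\end{equation}
Let $\mathbf i=\mathrm{diag}(i,-i)\in\HH$. For $a\in\C^2$, let $N_a$ be the matrix $b\mapsto[a,b]a$. It satisfies $AN_aA^*=N_{Aa}$ for every matrix $A$.

\subsection{Factorization}

\begin{lem}\label{lem:lift}
There is a homogeneous polynomial map $U:\HH\to\HH$ of degree $k$ such that
\[
UU^*=Q^k,\qquad F=U\mathbf iU^*.
\]
Its first column $\sigma$ has coprime entries, and spans the space of polynomial solutions of degree $k$ of $F\sigma=iQ^k\sigma$.
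\end{lem}

\begin{proof}
The matrix $F$ is trace-free, with eigenvalues $\pm iQ^k$. Choose a homogeneous polynomial eigenvector $\sigma$ for $iQ^k$ with coprime entries, and let $l$ be its degree. Let $\sigma^c$ be obtained by conjugating the coefficients in real coordinates. The matrix $U$ with columns $\sigma$ and $\sigma'=(-\sigma_2^c,\sigma_1^c)$ takes values in $\HH$ on $\R^4$, and $FU=Q^kU\mathbf i$.

The columns vanish only in codimension two, and they are eigenvectors for distinct eigenvalues when $Q\neq0$. Since $Q$ is irreducible, $\det U$ is a positive multiple of $Q^l$. We normalize it to be $Q^l$. Then $Q^lF=Q^kU\mathbf iU^*$, and
\begin{equation}\label{eq:UiU}
U\mathbf iU^*=i\big(2\sigma(\sigma^c)^{\mathsf T}-Q^l\big)
\end{equation}
is not divisible by $Q$. Neither is $F$, so $l=k$. The last assertion follows from coprimality.
\end{proof}

On the null cone, $U$ has rank one. By unique factorization,
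\begin{equation}\label{eq:rank1}
U(\zeta)a=c\,[\upsilon,a]\,\tau,
\end{equation}
where $c$ is a bihomogeneous polynomial in $(\alpha,\beta)$, and $\tau,\upsilon$ are bihomogeneous vectors with coprime entries. In particular, $F(\zeta)$ is a nonzero polynomial multiple of $N_\tau$.

We call \emph{linear factor} a map $L(v)=gv$ or $L(v)=gv^*$, where $g$ is a unit quaternion.

\begin{lem}\label{lem:peel}
The total degrees of $\tau$ and $\upsilon$ are odd. If $\tau=\alpha$, then $U=vU'$ with $U'$ polynomial. More generally, if $\tau$ has total degree one, then $U=LU'$ for a linear factor $L$. If $\upsilon$ has total degree one, then $U=U'L^*$.
\end{lem}

\begin{proof}
As $U$ is real, $\tau(j\alpha,j\beta)=\lambda\,j\tau(\alpha,\beta)$ for a constant $\lambda$. Applying this twice gives $\tau(-\alpha,-\beta)=-|\lambda|^2\tau(\alpha,\beta)$. So the total degree is odd, and we may rescale $\tau$ so that $\lambda=1$.

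If the degree is one, then $\tau=g\alpha$ or $\tau=g\beta$ with $g\in\HH$, which we normalize. Take $L=gv$ or $L=gv^*$ respectively. By \eqref{eq:zeta}, $L(\zeta)^*\tau=0$. Thus $L^*U$ vanishes on the cone, and $U'=L^*U/Q$ is polynomial. For $\upsilon$, apply the same argument to $U^*$.
\end{proof}

\subsection{Products}

We say that $F$ is a \emph{product} if
\begin{equation}\label{eq:prod}
F=L_1\cdots L_k\,\omega\,L_k^*\cdots L_1^*,
\end{equation}
where the $L_r$ are linear factors with coefficients $g_r$, and $\omega$ is a unit imaginary quaternion. The \emph{type} of the product records which factors involve $v$ and which involve $v^*$.

The total degrees of $c$, $\tau$ and $\upsilon$ add up to $2k$. Lemma \ref{lem:peel} and induction on $k$ therefore give the following.

\begin{lem}\label{lem:small}
If $k\leq2$, then $F$ is a product. If $k=3$ and $F$ is not a product, then $c$ is constant and $\tau,\upsilon$ have total degree $3$.
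\end{lem}

\begin{rmq}
The second case does occur. On $\C^2\cong\R^4$, take $\sigma=(z_1(|z_1|^2-\lambda|z|^2),z_2^3)$ with $\lambda=(3+i\sqrt3)/2$.
\end{rmq}

For a product, put $(x_r,y_r)=(\alpha,\beta)$ if $L_r=g_rv$, and $(x_r,y_r)=(\beta,\alpha)$ if $L_r=g_rv^*$. Put also $y_0=\alpha$. Formula \eqref{eq:zeta} gives
\begin{equation}\label{eq:sprod}
F(\zeta)=-[y_k,\omega y_k]\prod_{r=2}^k[y_{r-1},g_rx_r]^2\,N_{g_1x_1},\qquad
s=[y_k,\omega y_k]\prod_{r=1}^k[y_{r-1},g_rx_r]^2.
\end{equation}
A bracket such as $[\alpha,g\alpha]$ or $[\beta,g\beta]$ depends only on $\im g$. A mixed bracket such as $[\alpha,g\beta]=-2\langle g,\zeta\rangle$ is a nonzero real linear form in $\zeta$.

\begin{lem}\label{lem:unique}
The type and $\omega$ are determined by $F$, and so are the $g_r$ up to sign. In a smooth family of products of fixed type, not divisible by $Q$, these data vary smoothly.
\end{lem}

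\begin{proof}
Consider the linear equation $F(\zeta)gx=0$ for $g\in\HH$, where $x$ is $\alpha$ or $\beta$. By \eqref{eq:sprod}, it has nonzero solutions only for $x=x_1$, and these form the line $\R g_1$. A kernel of constant rank varies smoothly. Now replace $F$ by $L_1^*FL_1/Q^2$ and use induction.
\end{proof}

\subsection{The cubic case}

Assume that $k=3$. The two cubics $\sigma_1,\sigma_2$ cut out a cycle of degree $9$ in $\C\PP^3$. It lies on $\cQ$, since $\det U=Q^3$. Let $\gamma(\alpha,\beta)$ be its equation, with multiplicities, and let $(p,q)$ be its bidegree, so that $p+q=9$. Set $\gamma^c(\alpha,\beta)=\overline{\gamma(j\alpha,j\beta)}$.

\begin{lem}\label{lem:cubic}
The following statements hold.
\begin{itemize}
\item[(i)] The polynomial $\gamma\gamma^c$ divides $s^3$.
\item[(ii)] If $F$ is not a product, then $|p-q|\geq3$.
\item[(iii)] In a smooth family of maps $F$ not divisible by $Q$, the pair $(p,q)$ is locally constant and $\gamma$ can be chosen locally smooth.
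\item[(iv)] If a sequence of such maps converges to a map divisible by $Q$, then $|p-q|=1$ along a subsequence.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Gamma$ be a component of the cycle, and let $\mathcal O$ be the local ring of $\C\PP^3$ along $\Gamma$. The multiplicity of $\Gamma$ is the length of $\mathcal O/(\sigma_1,\sigma_2)$. The ideal contains $Q^3$. For each of its elements $y$, this length is thus at most three times the order of $y|_{\cQ}$ along $\Gamma$.

Taking for $y$ a local extension of $[\alpha,\sigma]$ shows that $\gamma$ divides $[\alpha,\sigma]^3$. By conjugation, $\gamma^c$ divides $[\alpha,\sigma']^3$. By \eqref{eq:UiU}, $s$ is a nonzero constant times $[\alpha,\sigma][\alpha,\sigma']$. This proves (i).

If $F$ is not a product, then $\sigma=\ell\tau$ on the cone, where $\ell$ has total degree $3$, by \eqref{eq:rank1} and Lemma \ref{lem:small}. Taking $y=\sigma_1$ and $y=\sigma_2$ shows that $\gamma$ divides $\ell^3$. Both have total degree $9$, so $p-q$ is an odd multiple of $3$. This proves (ii).

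Next, consider any pair of coprime cubics without a common zero in $\R\PP^3$. Its cycle lies in $\C\PP^3\setminus\R\PP^3$, which is a disc bundle over $\cQ$. The cycle thus has a class in $H_2(\cQ)=\mathbb Z^2$, which is given by the bidegree when the cycle lies on $\cQ$. The cycle depends continuously on the pair, so this class is locally constant. By Lemma \ref{lem:lift}, $\sigma$ can be chosen locally smooth in a smooth family. Hence $(p,q)$ is locally constant.

The resultant of $\sigma_1,\sigma_2$ restricted to a line is the Chow form of the cycle \cite[Chapter 3]{GKZ94}. A secant line of $\cQ$ meets the cycle only at its two points on $\cQ$. By comparing degrees, the resultant on the line through $\zeta(\alpha,\beta)$ and $\zeta(\alpha',\beta')$ is a nonzero constant times
\[
\gamma(\alpha,\beta)\,\gamma(\alpha',\beta')\,[\alpha,\alpha']^q\,[\beta,\beta']^p.
\]
The resultant is smooth in the parameters. Fixing a generic $(\alpha',\beta')$ and dividing proves (iii).

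For (iv), pass to a subsequence along which the lifts $U$ converge. By \eqref{eq:UiU}, the limit is divisible by $Q$. Its first column is therefore $(Q\ell_1,Q\ell_2)$, where $\{\ell_1=\ell_2=0\}$ is a line of $\cQ$. In a small ball around this pair, no pair has a real zero. The coprime pairs form the complement of a proper complex subvariety, hence a connected set, and they all have the same class.

We compute this class for $(Q\ell_1,Q'\ell_2)$, where $Q'$ is a generic quadric close to $Q$. The cycle is the sum of $\{Q=Q'=0\}$, two conics and the line. Their classes are $(2,2)$, $(1,1)$, $(1,1)$, and either $(1,0)$ or $(0,1)$. So $|p-q|=1$.
\end{proof}

\section{Frame flow ergodicity}\label{sec:erg}

We rely on the following reduction.

\begin{thm}[{\cite[Theorem 3.8]{CLMS24} and \cite[Theorem 4.1]{GPSU16}}]\label{thm:red}
Let $M$ be a closed, connected, oriented, negatively curved four-manifold whose frame flow is not ergodic. After passing to a finite cover, there is a smooth field $u(x,v)\perp v$ of unit vectors over $SM$ which is parallel along the geodesic flow and is an odd polynomial function of $v$.
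\end{thm}

This formulation can also be found in \cite[Proposition 2.1]{ZZ26}. The self-dual complex structure sending $v$ to $u(x,v)$ is $2(v\wedge u)^+$. It is an invariant complex structure in the sense of Definition \ref{df:inv}.

Both of our results follow from the next statement.

\begin{thm}\label{thm:gen}
Assume that $(M,g)$ has an invariant complex structure. Let $2k$ be the least degree of such a structure, of either orientation. If $k\geq1$, then:
\begin{itemize}
\item[(1)] For one of the two orientations, there is a nonzero conformal Killing tensor of type $(2k+2,2k)$.
\item[(2)] We have $k\geq4$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:low}]
If there is an invariant complex structure of degree at most $6$, then (2) gives $k=0$. A structure of degree $0$ does not depend on $v$, so it is parallel. This proves Theorem \ref{thm:low}.

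Assume now the hypotheses of Theorem \ref{thm:main}, and that the frame flow is not ergodic. By Theorem \ref{thm:red}, a finite cover has an invariant complex structure. Condition \eqref{eq:H} passes to this cover and does not depend on the orientation. If $k\geq1$, then (1) and (2) contradict Proposition \ref{pps:high}. So $k=0$ and the cover is K\"ahler.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Choose $F$ of degree $2k\geq2$, and orient $M$ so that $F$ takes values in $\Lambda^+$. We extend $F$ to a homogeneous polynomial on each tangent space. Invariance gives the polynomial identity $(\nabla_vF)(v)=0$.

Let $T$ be the restriction of $F$ to the null cone, and define $s$ by \eqref{eq:s}. Then $\cD T=0$ and $\cD s=0$. By minimality, $T\not\equiv0$. By Lemma \ref{lem:zero}, the set $\Omega_0=\{T\neq0\}$ is open, dense and connected. Section \ref{sec:alg} applies to $F_x$ for $x\in\Omega_0$.

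\smallskip
\emph{Proof of (1).} Suppose that $s\equiv0$. On $\Omega_0$, the matrix $F(\zeta)$ is a nonzero multiple of $N_\tau$, so $[\alpha,\tau]=0$. We may thus take $\tau=\alpha$. By Lemma \ref{lem:peel}, $v^*Fv$ is divisible by $Q^2$ on $\Omega_0$, hence everywhere by continuity.

The reflection of $T_xM$ in $v^\perp$ is parallel along the geodesic flow. It conjugates left multiplication by $F$ to right multiplication by $-v^*Fv$. We obtain an invariant complex structure of the opposite orientation and of degree at most $2k-2$. This contradicts the choice of $F$ and proves (1).

In particular, $\Omega=\{s\neq0\}\subset\Omega_0$ is open, connected and of full measure.

\smallskip
\emph{Proof of (2).} Suppose that $k\leq3$. We distinguish two cases.

\smallskip
\emph{Case 1: $F_x$ is a product for every $x\in\Omega$.} The maps of a given type form a compact set. By Lemma \ref{lem:unique} and connectedness, the type is constant on $\Omega$, and the brackets in \eqref{eq:sprod} are smooth up to sign. By uniqueness, they do not depend on the frame. None of them vanishes on $\Omega$.

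Assume that some $L_r$ involves $v$. For the first such $r$, the bracket $[y_{r-1},g_rx_r]$ equals $[\alpha,g_r\alpha]$. For the last such $r$, the next bracket is $[\beta,g_{r+1}\beta]$ if $r<k$, and $[\beta,\omega\beta]$ if $r=k$. Normalizing the imaginary parts gives complex structures $J_+$ and $J_-$ on $\Omega$, smooth up to sign. This contradicts Proposition \ref{pps:lines}.

So every $L_r$ involves $v^*$. By density and compactness, $F_x$ is given by \eqref{eq:prod}, with this type, at every point of $M$. All brackets $[y_{r-1},g_rx_r]$ are now mixed, so they never vanish, and $\Omega=M$. The real linear form $[\alpha,g_1\beta]$ then defines a line field on $M$, and $\chi(M)=0$. But a closed negatively curved four-manifold has $\chi(M)>0$, by the theorem of Chern and Milnor \cite{Che55}.

\smallskip
\emph{Case 2: $F_x$ is not a product for some $x\in\Omega$.} By Lemma \ref{lem:small}, $k=3$. By Lemma \ref{lem:cubic} (ii) and (iii), the pair $(p,q)$ is constant on $\Omega_0$ and satisfies $|p-q|\geq3$. Since $\Omega_0$ is dense, Lemma \ref{lem:cubic} (iv) shows that $\Omega_0=M$.

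The polynomial $\gamma\gamma^c$ is determined by $F_x$ up to a positive factor. Normalizing it gives a smooth, nowhere vanishing section $f_1$ of $V_{2p,2q}$ over $M$. By Lemma \ref{lem:cubic} (i), the quotient $f_2=s^3/f_1$ is a smooth section of $V_{24-2p,18-2q}$, and it is nonzero on $\Omega$. Lemma \ref{lem:factor} gives a smooth $1$-form $\theta$ such that
\[
\cD f_1=\theta(\zeta)f_1,\qquad\cD f_2=-\theta(\zeta)f_2.
\]
We apply Proposition \ref{pps:log} to $s$, $f_1$ and $f_2$ in turn, and obtain
\[
\int_Mt>0,\qquad(p-q)\int_Mt>0,\qquad(3-p+q)\int_Mt>0.
\]
Hence $0<p-q<3$, which contradicts $|p-q|\geq3$.

Both cases are impossible, so $k\geq4$.
\end{proof}

\begin{thebibliography}{CLMS25b}

\bibitem[B\"ar97]{Bar97} C. B\"ar, \emph{On nodal sets for Dirac and Laplace operators}, Comm. Math. Phys. 188 (1997).

\bibitem[Bri82]{Bri82} M. Brin, \emph{Ergodic theory of frame flows}, in: Ergodic theory and dynamical systems II, Progr. Math. 21, Birkh\"auser, 1982.

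\bibitem[BG80]{BG80} M. Brin and M. Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. 60 (1980).

\bibitem[BK84]{BK84} M. Brin and H. Karcher, \emph{Frame flows on manifolds with pinched negative curvature}, Compositio Math. 52 (1984).

\bibitem[BP03]{BP03} K. Burns and M. Pollicott, \emph{Stable ergodicity and frame flows}, Geom. Dedicata 98 (2003).

\bibitem[CLMS24]{CLMS24} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{On the ergodicity of the frame flow on even-dimensional manifolds}, Invent. Math. 238 (2024).

\bibitem[CLMS25a]{CLMS25a} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{Correspondence between Pestov and Weitzenb\"ock identities}, Math. Proc. Cambridge Philos. Soc. 178 (2025).

\bibitem[CLMS25b]{CLMS25b} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{The Pestov identity on the frame bundle and associated homogeneous fibrations}, preprint, 2025.

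\bibitem[Che55]{Che55} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955).

\bibitem[Feg76]{Feg76} H. D. Fegan, \emph{Conformally invariant first order differential operators}, Quart. J. Math. 27 (1976).

\bibitem[Fin37]{Fin37} P. Finsler, \emph{\"Uber das Vorkommen definiter und semidefiniter Formen in Scharen quadratischer Formen}, Comment. Math. Helv. 9 (1937).

\bibitem[GKZ94]{GKZ94} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[GPSU16]{GPSU16} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016).

\bibitem[Hom06]{Hom06} Y. Homma, \emph{Bochner--Weitzenb\"ock formulas and curvature actions on Riemannian manifolds}, Trans. Amer. Math. Soc. 358 (2006).

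\bibitem[Pat11]{Pat11} G. P. Paternain, \emph{B\"acklund transformations for transparent connections}, J. Reine Angew. Math. 658 (2011).

\bibitem[SW10]{SW10} U. Semmelmann and G. Weingart, \emph{The Weitzenb\"ock machine}, Compos. Math. 146 (2010).

\bibitem[Tho72]{Tho72} J. A. Thorpe, \emph{On the curvature tensor of a positively curved $4$-manifold}, Proc. Thirteenth Biennial Seminar of the Canadian Mathematical Congress, vol. 2, 1972.

\bibitem[Uhl89]{Uhl89} K. Uhlenbeck, \emph{Harmonic maps into Lie groups (classical solutions of the chiral model)}, J. Differential Geom. 30 (1989).

\bibitem[Wal90]{Wal90} P. G. Walczak, \emph{An integral formula for a Riemannian manifold with two orthogonal complementary distributions}, Colloq. Math. 58 (1990).

\bibitem[Wu26]{Wu26} W. Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.

\bibitem[ZZ26]{ZZ26} H. Zhang and S. Zhang, \emph{Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

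\end{thebibliography}

\end{document}
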